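\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{On Relative--Error Quantile Summaries of Individual Sequences}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In the context--tree predictor of Ziv and Merhav, a context is extended only after it has been used a prescribed number of times. We apply this rule to the streaming quantile problem. A deterministic machine reads $N$ symbols from an ordered alphabet of size $U$, and must be able to report the rank of every letter within a factor of $1\pm\eps$. Since 2006, the best bound that exploits the alphabet has been $O(\eps^{-1}\log(\eps N)\log U)$ words of memory, and machines that only compare symbols are known to need $\Omega(\eps^{-1}\log^2(\eps N))$ words.

We show that $O(\eps^{-1}\log(\eps N))$ words suffice, and we determine the optimal number of bits up to an absolute constant: it is $\Theta(\min\{U,\eps^{-1}\log(\eps N)\}\cdot[\log(\eps N)+\log(\eps U)])$. The scheme lets neighboring contexts be joined again, so that only a few of them carry counters at any time. The same device gives a deterministic, fully mergeable summary with additive error in $O(\eps^{-1}\log\log N)$ words, where the q--digest takes $O(\eps^{-1}\log U)$.
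\end{abstract}

\section{Introduction}

Estimating ranks, or equivalently quantiles, in one pass and with little memory is one of the basic problems of data streams. An additive error of $\eps N$ says nothing about the extreme quantiles, which are often the ones of interest. Gupta and Zane \cite{GZ} therefore asked for {\it relative} error: a letter of rank $R$ should be ranked to within $\eps R$.

Let a {\it word} be $\log(NU)$ bits. Among deterministic schemes, that of Cormode, Korn, Muthukrishnan and Srivastava \cite{CKMS06} uses $O(\eps^{-1}\log(\eps N)\log U)$ words, and that of Zhang and Wang \cite{ZW} uses $O(\eps^{-1}\log^3(\eps N))$. Cormode and Vesel\'y \cite{CV} showed that a deterministic scheme which only compares symbols must store $\Omega(\eps^{-1}\log^2(\eps N))$ of them. For unrestricted schemes over a large alphabet, the known lower bound is only $\Omega(\eps^{-1}\log(\eps N))$ words \cite{CKMS05},\cite{CKLTV}. Randomized schemes have approached it, up to factors involving $\log(1/\eps)$ and $\log\log N$ \cite{GSWY},\cite{DV}. For {\it additive} error, Gupta, Singhal and Wu \cite{GSW} broke the comparison barrier with a deterministic scheme of $O(1/\eps)$ words. The corresponding question for relative error has remained open.

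Our starting point is the prediction algorithm of Ziv and Merhav \cite{ZM}. There, a context is extended by one bit after about $M$ uses, and the analysis balances two consequences of this rule. Only $O(N/M)$ contexts are ever created, and each context that is too coarse for a given reference tree is used only $O(M)$ times. We let the context of a symbol be a prefix of its binary expansion, and we let the reference tree be the one that decides whether a symbol exceeds the queried letter. The first fact then bounds the memory, and the second bounds the error. The same balance underlies the q--digest \cite{SBAS}, which predates \cite{ZM}. As observed in \cite{GSW}, the shape of such a tree costs $O(1)$ bits per node, and the real expense lies in the counters at its leaves.

We add two ingredients. The first is an operation that {\it joins} two neighboring contexts. It frees a counter, and it costs every letter involved only one more future extension. The second is a rule for sharing the counters among the different scales of rank. The division into scales with a shared memory comes from Gribelyuk, Sawettamalya, Wu and Yu \cite{GSWY}, and our joins follow the binary--counter schedule of \cite{CKLTV}, in the variable--precision form of \cite{GSWY}. What is new in the sharing rule is a system of slowly decaying weights, which loses only a constant factor.

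Section 2 defines the problem and states the results. The scheme is presented and analyzed in Section 3, and the matching lower bound is proved in Section 4. Mergeable summaries are treated in the appendix.

\section{Problem Formulation and Main Results}

Let $x^N=(x_1,\ldots,x_N)$ be an arbitrary sequence over $\{0,1,\ldots,U-1\}$. The {\it rank} of a letter $u$ at time $t$ is
\begin{equation}
R_t(u)=|\{\tau\le t:~x_\tau\le u\}|.
\end{equation}
An {\it $S$--state rank estimator} has a fixed initial state $q_0$, next--state functions $q_t=g_t(x_t,q_{t-1})$ with values in a set of size $S$, and output functions $\hat R_t(u)=f_t(q_t,u)$. It is {\it $\eps$--accurate} if
\begin{equation}
|\hat R_t(u)-R_t(u)|\le\eps R_t(u)
\end{equation}
for every $x^N$, every $t\le N$ and every $u$. Let $B(N,U,\eps)$ be the least value of $\log S$ among $\eps$--accurate estimators. Logarithms are to the base 2. Two questions arise:
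\begin{itemize}
\item[1.] How does $B(N,U,\eps)$ grow with its three arguments?
\item[2.] Is this growth rate attained by an explicit algorithm, when its working memory is counted too?
\end{itemize}

\begin{theorem}
Let $\eps\le 1/64$, $\eps N\ge 2^{16}$ and $\eps U\ge 2$. Then, with absolute implied constants,
\begin{equation}
\label{main}
B(N,U,\eps)=\Theta\left(\min\left\{U,\frac{\log(\eps N)}{\eps}\right\}\cdot\left[\log(\eps N)+\log(\eps U)\right]\right).
\end{equation}
The upper bound is attained, working memory included, by a deterministic algorithm whose amortized time per symbol is polynomial in $1/\eps$ and $\log(NU)$.
\end{theorem}

A summary of a multiset is {\it fully mergeable} \cite{ACHPWY} if the summaries of two multisets can be combined into a summary of their union, and the guarantees on size and error hold under every pattern of such merges, starting from single symbols.

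\begin{theorem}
For $0<\eps<1$ and $N,U\ge 4$, there is a deterministic, fully mergeable summary of $O(\eps^{-1}\log(NU)\log\log N)$ bits which, for a multiset of $n\le N$ symbols, gives every rank to within $\eps n$.
\end{theorem}

\noindent
{\bf Discussion:}
The memory in Theorem 1 is at most $O(\eps^{-1}\log(\eps N))$ words. This saves a factor of $\log U$ over \cite{CKMS06}, and it is a factor of $\log(\eps N)$ below what any deterministic comparison--based scheme can achieve. When $\log U=\Theta(\log N)$, the number of bits falls from $O(\eps^{-1}\log^3N)$ to $O(\eps^{-1}\log^2N)$.

The two terms in the square brackets of (\ref{main}) have different origins. The term $\log(\eps U)$ is the price of writing down the answers, and it is present even off line. The term $\log(\eps N)$ is the price of counting deterministically. We obtain it by adapting a potential argument of Wang \cite{Wang}.

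As for Theorem 2, the benchmark among deterministic, fully mergeable summaries is the q--digest, with $O(\eps^{-1}\log U)$ words. To our knowledge, the scheme of \cite{GSW} has not been made fully mergeable. Theorem 2 comes within a factor of $\log\log N$ of its $O(1/\eps)$ words. We do not know whether this factor is needed, and we do not claim that the scheme of Theorem 1 is fully mergeable.

\section{A Context--Tree Scheme -- Proof of Sufficiency}

The exact histogram, written with self--delimiting counters, takes $O(U\log(2+N/U))=O(U\log(\eps N))$ bits. It is therefore enough to give a scheme with $O(LW/\eps)$ bits, where
\begin{equation}
L=\lceil\log(\eps N)\rceil,\qquad h=\lceil\log(\eps U)\rceil,\qquad W=L+h.
\end{equation}
Let $k$ be the least even integer with $k\ge c/\eps$. The absolute constant $c\ge 1$ will be chosen at the end, and until then no implied constant depends on it. Note that $U\le k2^h$ and $N\le k2^L$.

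Each symbol $x_t$ is turned into $W$ {\it items} of value $x_t$. The scheme keeps all items, but it lowers their values to make them cheap to describe. Its estimate $\hat R_t(u)$ is $1/W$ times the number of items whose current value is at most $u$. An item {\it crosses} $u$ when its value changes from more than $u$ to at most $u$. If $E_t(u)$ is the number of crossings up to time $t$, then
\begin{equation}
\label{est}
W\hat R_t(u)=WR_t(u)+E_t(u).
\end{equation}

\subsection*{The context structure}

A {\it context structure} with origin $a$ and threshold $M$ is built on a binary forest of intervals. Its $k$ roots are $[a+j2^h,a+(j+1)2^h)$, $0\le j<k$, and the children of a node are its two halves. The leaves are called {\it cells}.

The cells are grouped into {\it contexts}. A context is a sequence of consecutive cells, together with a binary {\it join tree} whose leaves are these cells, in order. We identify a context with the interval that it covers. Each context has a counter of fewer than $M$ {\it pending} items, whose value is the left end of the context. Initially, each root is a cell and a context, and all counters are zero. There are three operations.

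\begin{itemize}
\item[1.] {\it Insertion of an item.} Its value is lowered to the left end of the context that contains it, and it becomes pending there. If the counter reaches $M$, these $M$ items are sealed into a {\it packet}, the counter returns to zero, and the context is {\it split} in two. If the context has several cells, the split removes the root of its join tree. If it is one cell of length at least 2, that cell is halved. A context of length 1 is not split.
\item[2.] {\it Join of two adjacent contexts.} Their join trees become the two subtrees of a new root. The pending items of the right context are lowered to the left end of the left one, and the counters are added. If the sum is at least $M$, then $M$ of these items are sealed into a packet, without a split.
\item[3.] {\it Cut at $b$.} All nodes and contexts whose left end is at least $b$ are deleted, and all items of value at least $b$ are taken out. The deleted cells are removed from the join tree of the last surviving context, and any node of that tree left with one child is contracted.
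\end{itemize}

A packet sits at the left end of a cell and never moves within the structure. We now derive the two estimates that correspond to those of \cite{ZM}.

First, suppose that the structure holds at most $n$ items. Each internal node of the forest owns the packet that was sealed when it was halved. This packet sits at the left end of the node, so it survives as long as the node does. Hence
\begin{equation}
\label{size}
\mbox{number of packets}\le n/M,\qquad \mbox{number of cells}\le k+n/M.
\end{equation}
Write the forest and the join trees in preorder, and write the number of packets at each cell in unary. This describes everything except the origin and the counters in $O(k+n/M)$ bits.

Second, consider a letter $u$ from the creation of the structure up to any time at which $u$ is still covered by a cell. Suppose that its context has taken part in $\gamma$ joins and $\sigma$ splits. Let $\ell$ be the depth of the cell of $u$ in its join tree, plus the logarithm of the length of that cell. Then $\ell$ starts at $h$ and is never negative. It rises by 1 at each of these joins, falls by 1 at each of these splits, and does not rise at a cut. Thus $\sigma\le h+\gamma$.

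These joins and splits divide time into $\sigma+\gamma+1$ periods. An item crosses $u$ on insertion only if it falls into the context of $u$ and this context has length at least 2. That happens at most $M$ times per period. A join causes crossings of $u$ only if it involves the context of $u$, and then it causes fewer than $M$. Therefore
\begin{equation}
\label{cross}
\mbox{number of crossings of }u~\le~ M(\sigma+2\gamma+1)~\le~ M(h+3\gamma+1).
\end{equation}

\subsection*{The stages}

The items are divided among {\it stages} $s=0,1,\ldots,L$. Put $C_s=2^skW$. The scheme maintains boundaries
\[
0=a_0\le a_1\le\cdots\le a_L\le a_{L+1}=U,
\]
with $a_s=U$ initially for all $s\ge 1$. The items of stage $s$ will have values in $[a_s,a_{s+1}]$. Stage 0 stores its items exactly. Stage $s\ge 1$ is empty until it first receives items. From then on it uses a context structure with origin $a_s$ and threshold $2^s$, and one extra counter.

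The $W$ items of $x_t$ are inserted into the stage $s$ for which $a_s\le x_t<a_{s+1}$. If this stage now holds at least $3C_s$ items, it {\it overflows}, as follows.
\begin{itemize}
\item[1.] Its $2C_s=C_{s+1}$ largest items are removed, and $a_{s+1}$ is set to the smallest value among them.
\item[2.] If $s\ge 1$, its structure is cut at $a_{s+1}$. Any remaining items of value exactly $a_{s+1}$ are kept in the extra counter.
\item[3.] Stage $s+1$ starts a new structure with origin $a_{s+1}$. All its former items and the $C_{s+1}$ new ones are inserted into it, with their current values. When this is finished, stage $s+1$ overflows in turn if it holds at least $3C_{s+1}$ items.
\end{itemize}

The lifetime of one structure of a stage is called a {\it run} of that stage. The boundaries never increase. Stage $s$ always holds fewer than $4C_s$ items, and fewer than $3C_s$ between symbols. Stage $L$ never overflows, since $NW\le C_L$. By (\ref{size}), every stage has at most $4kW$ packets and at most $5kW$ cells.

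\subsection*{The schedule of joins}

Number the contexts of a stage $1,2,\ldots$ from the left. A {\it compaction of level $j$} joins the pairs $(jk+1,jk+2)$, $(jk+3,jk+4)$, and so on. An unpaired last context is left alone.

Each stage $s\ge 1$ has a {\it clock} $z_s$, which is set to zero at the start of each run. It also has an integer {\it weight} $w_s$, which is initially zero and is never reset. Define
\begin{equation}
P_s=1+\sum_{i=s}^Lw_i,\qquad P_{L+1}=1,\qquad H_s=1+\left\lfloor\log\frac{P_s}{P_{s+1}}\right\rfloor .
\end{equation}
After every insertion of an item, as long as some stage has more than $(H_s+1)k$ contexts, take the least such $s$ and do the following.
\begin{itemize}
\item[1.] Advance $z_s$ to the least multiple of $2^{-H_s}$ that is strictly larger than $z_s$.
\item[2.] Compact stage $s$ at level $j$, the least integer $j\ge 0$ for which $2^jz_s$ is an integer.
\item[3.] Add $P_{s+1}$ to $w_s$. Then, for each $i>s$, subtract $\lfloor 4^{s-i}w_i\rfloor$ from $w_i$.
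\end{itemize}
Since $j\le H_s$, each compaction reduces the number of contexts by at least $k/2$, and so the loop ends. This completes the description of the scheme.

The clock has the following property.
\begin{itemize}
\item[$(*)$] Within a run, between two compactions of the same level $j\ge 1$, there is one of a level below $j$.
\end{itemize}
Indeed, the two clock values are distinct odd multiples of $2^{-j}$, so a multiple $v$ of $2^{-(j-1)}$ lies strictly between them. Consider the first step that brings the clock to $v$ or beyond. If $H_s\ge j-1$ at this step, then the clock lands exactly on $v$, and the level is at most $j-1$. Otherwise, the level is at most $H_s<j-1$.

\subsection*{Memory}

Divide the history of stage $i\ge 1$ into {\it segments}, at the overflows of stages $i-1$ and $i$. A segment starts with at most $5kW$ contexts. It contains at most $4kW$ splits, because each split seals a packet that stays until the segment ends. Consequently,
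\begin{equation}
\label{seg}
\mbox{number of compactions in a segment}~\le~\frac{9kW}{k/2}=18W.
\end{equation}
An item leaves a given stage at most once, so each stage overflows at most $NW/(2kW)\le 2^{L-1}$ times. Thus each stage has at most $2^{L+1}$ segments, and there are at most $36LW2^L$ compactions in all.

A compaction of stage $s$ increases $\sum_i4^iw_i$ by at most
\[
4^sP_{s+1}-\sum_{i>s}4^i\left(4^{s-i}w_i-1\right)=4^s+\sum_{i>s}4^i\le 4^{L+1}.
\]
Hence, at all times and for all $s$,
\begin{equation}
\label{P}
0\le\log P_s\le\log\left(1+4^{L+1}\cdot 36LW2^L\right)=O(W).
\end{equation}
The definition of $H_s$ telescopes, so that $\sum_s(H_s+1)\le 2L+\log P_1=O(W)$. All stages together therefore have $O(kW)$ contexts whenever the loop ends. Before it next ends, their number can rise by at most $k+1$, through one new structure and one split.

Each counter takes at most $L+1$ bits, so the counters take $O(kLW)$ bits in total. The rest of a stage $s\ge 1$ takes $O(kW)$ bits. This includes its boundary, extra counter, weight and clock, each of which has $O(W+\log k)$ bits. Stage 0 holds at most $3k$ symbols, and their sorted differences take $O(k\log(2+U/k))=O(kW)$ bits. The total is $O(kLW)$.

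Every operation and query can be carried out in polynomial time by scanning these strings and writing new copies, with a constant number of $O(W+\log k)$--bit registers. During an overflow, the items awaiting insertion are read from copies of the old strings of the two stages. So the working memory is $O(kLW)$ too. A new run of stage $s$ starts with fewer than $4C_s$ insertions, which we charge to the $C_s$ items that enter the stage. This gives $O(LW)$ insertions per symbol on average, and hence the stated time bound.

\subsection*{Accuracy}

We first show that the clock stays small:
\begin{equation}
\label{clock}
z_s=O(W)\quad\mbox{throughout every run of every stage }s.
\end{equation}
Fix a run of stage $s$. For $0\le i<s$, let $F_i$ be the number of overflows of stage $i$ inside this run, so that $F_{s-1}=0$. For $1\le i<s$, stage $i$ receives at least $F_{i-1}C_i$ items during the run, releases $2F_iC_i$ items, and holds fewer than $4C_i$ at the end. Thus $F_{i-1}\le 2F_i+3$, which gives $F_i\le 3(2^{s-1-i}-1)$. The run therefore meets at most $1+F_{i-1}+F_i\le 5\cdot 2^{s-i}$ segments of stage $i$. By (\ref{seg}), it contains at most $90W2^{s-i}$ compactions of that stage.

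Now follow $\log P_s$ along the run.
\begin{itemize}
\item A compaction of a stage $i\ge s$ adds $P_{i+1}$ to $P_s$ and subtracts at most $P_{i+1}/4$, so it does not decrease $P_s$.
\item In particular, let $i=s$, and put $r=P_{s+1}/P_s\le 1$, evaluated just before the compaction. Then $\log P_s$ rises by at least $\log(1+3r/4)\ge 3r/4$, while $z_s$ advances by at most $2^{-H_s}\le r$.
\item A compaction of a stage $i<s$ multiplies $P_s$ by at least $1-4^{i-s}$, so it lowers $\log P_s$ by at most $2\cdot 4^{i-s}$.
\end{itemize}
Summing these changes and using (\ref{P}), we obtain
\[
\frac34z_s\le O(W)+\sum_{i<s}90W2^{s-i}\cdot 2\cdot 4^{i-s}=O(W),
\]
which is (\ref{clock}).

Next, fix a letter $u$, and say that it is {\it exposed} to stage $s$ while $a_s\le u<a_{s+1}$. The values in stage $s$ stay within $[a_s,a_{s+1}]$, so this stage can cause crossings of $u$ only during the exposure. Since the boundaries never increase, the exposure is a single time interval. While it lasts, no item of value at most $u$ leaves the stage.

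The exposure meets at most four runs. Indeed, each of these runs other than the first brings in $C_s$ items whose values are at most the previous $a_s$, and hence at most $u$. Before a fifth run, the stage would hold at least $3C_s$ items between symbols, which is impossible.

Consider the part of one run during which $u$ is exposed. It is an initial part, because $a_s$ is constant in a run. Let $p$ be the position of the context of $u$, counted from the left. Initially $p\le k$. The position rises, by 1, only when this context or one to its left is split. Each such split seals a packet of value at most $u$, and that packet stays. So the total rise of $p$ is at most $4kW$.

Say that a compaction of level $j$ {\it touches} $u$ if $p>jk$. Only such a compaction can join the context of $u$, and it changes $p$ into $jk+\lceil(p-jk)/2\rceil$. Nothing else lowers $p$. Every touching compaction is of at least one of three kinds.
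\begin{itemize}
\item[(a)] $p>(j+1)k$. Then $p$ falls by at least $k/2$. This occurs at most $(k+4kW)/(k/2)=8W+2$ times.
\item[(b)] $j=0$. Then the clock reaches a new integer. By (\ref{clock}), this occurs $O(W)$ times.
\item[(c)] $j\ge 1$ and $jk<p\le(j+1)k$. Afterwards $jk<p\le jk+k/2$. Let $j'$ be the level of the next touching compaction, if there is one. We cannot have $j'=j$, since the intermediate compaction supplied by $(*)$ would touch $u$. If $j'<j$, then the next one is of kind (a). If $j'>j$, then $p$ has risen by more than $k/2$ in between, which can occur at most $8W$ times. So kind (c) occurs at most $1+(8W+2)+8W$ times.
\end{itemize}
Thus $\gamma=O(W)$ in (\ref{cross}), and the run causes $O(2^sW)$ crossings of $u$.

Finally, let $s$ be the largest index with $a_s\le u$ at time $t$. The letter $u$ has never been exposed to a higher stage. If $s=0$, then $E_t(u)=0$. Otherwise, summing over at most four runs of each of the stages $1,\ldots,s$ gives $E_t(u)\le c_12^sW$, for an absolute constant $c_1\ge 1$. On the other hand, the overflow that last set $a_s$ left at least $C_{s-1}=2^{s-1}kW$ items of value at most $a_s$, and values never increase. So $W\hat R_t(u)\ge 2^{s-1}kW$, and
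\[
E_t(u)\le\frac{2c_1}{k}\,W\hat R_t(u)\le\frac{2c_1\eps}{c}\left[WR_t(u)+E_t(u)\right].
\]
With $c=4c_1$, this yields $E_t(u)\le\eps WR_t(u)$. By (\ref{est}),
\[
R_t(u)\le\hat R_t(u)\le(1+\eps)R_t(u),
\]
and the upper bound of Theorem 1 is proved. $\Box$

\medskip
We close the section with two remarks.
\begin{itemize}
\item[1.] The horizon need not be known. Divide the sequence into consecutive parts of lengths $\lceil 2^{2^j}/\eps\rceil$, $j=4,5,\ldots$, keep one summary per part, and add up their estimates. Relative error is preserved under addition. The bounds on the sizes grow geometrically, so their sum has the order of the last one.
\item[2.] The application considered in \cite{GZ} was counting inversions. Reverse the order of the alphabet, and just before inserting $x_t$, estimate the number of earlier symbols that are larger than $x_t$. The sum of these estimates is within a factor of $1+\eps$ of the number of inversions. For $U$ polynomial in $N$, this deterministic algorithm uses $O(\eps^{-1}\log^2N)$ bits.
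\end{itemize}

\section{Proof of Necessity}

Let an $\eps$--accurate estimator with $S$ states be given, and put
\[
m=\left\lfloor\frac{1}{64\eps}\right\rfloor,\quad T=2^{\lfloor\frac12\log(\eps N)\rfloor},\quad J=\min\{\log T,\lfloor\eps U\rfloor\},\quad d=mJ.
\]
Then $\log T\ge 8$, $d\le U/64$, and $d=\Theta(\min\{U,\eps^{-1}\log(\eps N)\})$. It suffices to show that $\log S$ is both $\Omega(d\log T)$ and $\Omega(d\log(\eps U))$.

Take $d$ consecutive intervals of the alphabet, each of length $\lfloor U/d\rfloor$. As in \cite{CKMS05},\cite{CKLTV}, we give them geometrically growing multiplicities, $\mu_i=2^{\lceil i/m\rceil-1}$ for $1\le i\le d$. Note that $\mu_1+\cdots+\mu_i\le 2m\mu_i$. A {\it round} chooses one letter from each interval, and feeds the estimator $\mu_i$ copies of the letter chosen from interval $i$. A round has at most $mT$ symbols, so $2T$ rounds fit within the horizon $N$.

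After $t$ rounds, the rank of a letter $u$ in interval $i$ equals $t(\mu_1+\cdots+\mu_{i-1})+\mu_in(u)$, where $n(u)$ is the number of rounds whose $i$--th choice was at most $u$. This rank is at most $2mt\mu_i$. Hence the state determines every $n(u)$ to within
\begin{equation}
\label{acc}
2\eps mt\le t/32.
\end{equation}
For $t=1$, the state therefore determines all $d$ choices. Since $\lfloor U/d\rfloor\ge U/(2d)\ge\eps U/J$ and $J\le T$, we get
\begin{equation}
\label{lb1}
\log S\ge d\log\lfloor U/d\rfloor\ge d\log(\eps U)-d\log T.
\end{equation}

For the second bound we follow the potential method of \cite{Wang}. Use only the first two letters of each interval. A round is then a vector $v\in\{0,1\}^d$, where $v_i=1$ means that the first letter of interval $i$ is chosen. For a state $q$ that is reachable after $t$ rounds, let $\alpha_i(q)$ and $\beta_i(q)$ be the minimum and the maximum of the $i$--th coordinate of the sum of the rounds, over all $t$--round inputs that lead to $q$. By (\ref{acc}), $\beta_i(q)-\alpha_i(q)\le t/16$.

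For $y\in\{1,\ldots,T\}^d$ and $T\le t\le 2T$, define
\[
\phi_t(y)=\max_q\sum_{i=1}^d[\beta_i(q)-y_i],
\]
where $q$ ranges over the states reachable after $t$ rounds that satisfy $\alpha_i(q)\le y_i$ for all $i$. Some $t$--round input has sum exactly $y$, so the range is nonempty and $\phi_t(y)\ge 0$. Also, $\phi_t(y)\le dt/16\le dT/8$.

Let $t<2T$, and let $q$ attain the maximum. From $q$, feed the round in which $v_i=1$ exactly when $\alpha_i(q)<y_i$. The resulting state $q'$ satisfies $\alpha_i(q')\le\alpha_i(q)+v_i\le y_i$ and $\beta_i(q')\ge\beta_i(q)+v_i$. Therefore
\begin{equation}
\label{gain}
\phi_{t+1}(y)\ge\phi_t(y)+|\{i:~\alpha_i(q)\ne y_i\}|.
\end{equation}
Now draw $y$ uniformly. For each $t$, the probability that some reachable state has $\alpha_i(q)=y_i$ in at least $d/2$ coordinates is at most $S2^dT^{-d/2}$. If this were at most $1/2$, then by (\ref{gain}) the mean of $\phi_t$ would rise by at least $d/4$ per round. The mean of $\phi_{2T}$ would be at least $dT/4$, a contradiction. Thus
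\begin{equation}
\label{lb2}
\log S\ge\frac d2\log T-d-1\ge\frac d4\log T.
\end{equation}
Adding four times (\ref{lb2}) to (\ref{lb1}) gives $5\log S\ge d\log(\eps U)$. Together with (\ref{lb2}), this proves the lower bound of Theorem 1. $\Box$

\section*{Appendix}
\renewcommand{\theequation}{A.\arabic{equation}}
\setcounter{equation}{0}

Here we prove Theorem 2. The difficulty is that the term $Mh$ of (\ref{cross}) must not be paid again at every merge. We avoid this by letting the permitted error at a point depend on its depth in the context tree.

Enlarge the alphabet so that $U=2^g$. Let $D(0)=0$, and for $0<p<U$, let $D(p)$ be the least depth of a dyadic subinterval of $[0,U)$ whose left end is $p$. Thus $D(p)\le g$. Let $\delta$ be the largest power of two not exceeding $\eps/(c'\log(NU))$, where $c'$ is a large absolute constant.

For a weighted multiset $Y$, let $Y(p)$ be the weight of its elements below $p$. We say that $Y$ {\it represents} a multiset $X$ of size $\nu$ with {\it excess} $e\ge 0$ if its total weight is at least $\nu$ and
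\begin{equation}
\label{rep}
X(p)\le Y(p)\le X(p)+\delta\nu D(p)+e,\qquad 0\le p<U.
\end{equation}
We also call $\nu$ the size of $Y$, and we store it exactly. Under unions, sizes and excesses add. Capping $Y(\cdot)$ at $\nu$ preserves (\ref{rep}).

\subsection*{One context structure}

Take a context structure with the single root $[0,U)$ and no cuts. Its items have a common weight $\rho$, and its threshold $M$, a multiple of $\rho$, is measured in weight. Whenever there are more than $m'=2m$ contexts, join them in pairs from the left. Insert $Y_1,\ldots,Y_r$, one after another, {\it each in increasing order of values}. Suppose that $Y_j$ represents $X_j$, of size $\nu_j$, with excess $e_j$, and that $M\le\delta\nu_1$. Let $\bar n$ be the total weight inserted. We claim that the contents of the structure represent the union of the $X_j$ with excess
\begin{equation}
\label{exc}
e_1+\cdots+e_r+M+3\bar n/m.
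\end{equation}

The left inequality in (\ref{rep}) holds because values only decrease. Each compaction removes $m$ contexts, so the number $\gamma$ of compactions is at most $\bar n/(Mm)$. Fix $p>0$. At any moment, let $a$ be the left end of the cell that contains $p$, and let $\lambda$ be the smaller of $D(p)$ and the depth of this cell. Then $a\le p$ and $D(a)\le\lambda$. Call an item {\it low} if its value on arrival is below the current $a$. The items that end up below $p$ fall into three groups.

The first group consists of the last low item of $Y_1$ and all items before it. Let $a^*$ and $\lambda^*$ be the values of $a$ and $\lambda$ when this item arrives. If there is no such item, the group is empty and we put $a^*=\lambda^*=0$. Since $Y_1$ is sorted, the weight of the group is at most
\[
Y_1(a^*)\le X_1(p)+\delta\nu_1\lambda^*+e_1.
\]

The second group consists of the low items of $Y_j$, $j\ge 2$. For each $j$, their weight is at most $Y_j(p)\le X_j(p)+\delta\nu_jD(p)+e_j$.

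Every other item that ends up below $p$ is not low and arrives after the first group. It either crosses $p-1$ in a join, or is inserted into a context that contains both $p-1$ and $p$. The joins account for weight at most $M\gamma$. A context that contains both letters receives weight at most $M$ before it is joined or split. It is joined at most $\gamma$ times. It is split by removal of a root at most $\gamma$ times, since the depth of the cell of $p-1$ in its join tree starts at zero. It is split by halving at most $D(p)-\lambda^*$ more times, since each such halving raises $\lambda$ by 1. So the third group has weight at most
\[
M[D(p)-\lambda^*]+M(3\gamma+1)\le\delta\nu_1[D(p)-\lambda^*]+M+3\bar n/m.
\]
The terms in $\lambda^*$ cancel when the three groups are added, and (\ref{exc}) follows.

\subsection*{The mergeable summary}

Consider a summary of size $n$, and put $t=\lceil\log n\rceil$. A size $\nu$ with $1\le\nu\le n$ has {\it class} $i\ge 0$ if
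\[
2^i\le\log(2^{t+1}/\nu)<2^{i+1}.
\]
There are $O(\log\log N)$ classes. For each class, the summary has one structure as above, which is either empty or represents a multiset whose size is of that class. Its parameters are
\[
m_i=\left\lceil\frac{1}{\delta 2^i}\right\rceil,\qquad\rho_i=\delta\,2^{t+1-2^{i+1}}.
\]
Before a multiset $Y$ of size $\nu$ and class $i$ is inserted, its cumulative weights are rounded up to multiples of $\rho_i$. This adds at most $\rho_i<\delta\nu$ to its excess and to its weight. When the contents of a structure are read out, they are capped at their size.

A {\it session} of structure $i$ starts from scratch, with a first input of some size $\nu_1$. Its threshold $M$ is the largest power of two not exceeding $\delta\nu_1$, which is a multiple of $\rho_i$. To {\it add} a multiset $Y$ of class $i$ to the summary, let $Z$ be the contents of structure $i$.
\begin{itemize}
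\item[1.] If a session is open, and the size of $Y\cup Z$ is at most $2\nu_1$ and of class $i$, then insert $Y$.
\item[2.] Otherwise, empty the structure. If $Y\cup Z$ has class $i$, start a new session with $Y\cup Z$ as its first input. If not, its class is smaller, and it is added by the same rule.
\end{itemize}
A single symbol is summarized by adding it to an empty summary with $t=0$. To merge summaries of sizes $n'\ge n''$, put $n=n'+n''$. If $\lceil\log n\rceil=\lceil\log n'\rceil$, add the entire contents of the smaller summary to the larger one, as a single multiset. Otherwise, add the union of the contents of both to an empty summary with the new value of $t$. In that case the union has class 0.

A session receives weight at most $4\nu_1$, so it has at most $8/\delta$ packets. It has $O(m_i)$ counters, and each takes $O(2^i)$ bits, because $M/\rho_i\le 2^{2^i}$. Since $2^i\le\log N+2=O(1/\delta)$, each structure takes $O(1/\delta)$ bits. The whole summary takes $O(\delta^{-1}\log\log N)$ bits, as claimed.

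It remains to bound the total excess. By (\ref{exc}), a session of class $i$ adds excess $O(\delta 2^i\nu_1)$, rounding included. Consider a maximal chain of sessions of one structure, each of which passes its contents to the next. The size $\nu_1$ more than doubles at each step of the chain. So the whole chain adds excess $O(\delta 2^i)$ per symbol represented at its end, and we charge this amount to each such symbol.

When a symbol enters a larger summary from one of size $n''$, it enters at a class $i$ with
\[
2^i\le 2+\log(n/n'')\le 3\log(n/n'').
\]
Until that summary is itself absorbed or replaced, the symbol moves only to smaller classes. Its charges over this time therefore add up to $O(\delta\log(n/n''))$. Over the history of the symbol, these logarithms sum to at most $\log N$. A symbol is also added to an empty summary at most $\log N+2$ times, since $t$ increases each time, and each such event leads to a charge of $O(\delta)$.

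The total excess is thus $O(\delta n\log N)$. The rank of $u<U-1$ is $X(u+1)$, and the rank of $U-1$ is the stored size $n$. By (\ref{rep}), every rank is known to within $\delta n[g+O(\log N)]$, which is at most $\eps n$ when $c'$ is large enough. $\Box$

\end{document}
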